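\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\P{\mathbb P}
\def\H{\mathrm H}\def\Br{\mathrm{Br}}\def\CH{\mathrm{CH}}\def\Sha{\mathrm{Sha}}
\def\Sel{\mathrm{Sel}}\def\Hom{\mathrm{Hom}}\def\End{\mathrm{End}}
\def\Gal{\mathrm{Gal}}\def\inv{\mathrm{inv}}\def\Frob{\mathrm{Frob}}
\def\cR{\mathcal R}\def\cN{\mathcal N}\def\cB{\mathcal B}\def\cA{\mathcal A}
\def\cK{\mathcal K}\def\cP{\mathcal P}\def\cO{\mathcal O}\def\fs{\mathfrak s}
\def\pf{\noindent{\em Proof.} }\def\qed{\ $\Box$\medskip}

\title{Weak approximation for zero-cycles on products of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a product of pairwise non-isogenous elliptic curves over a number
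field $k$. Suppose that $k$ has a real place, or that none of the
$j$-invariants is integral. Assuming the finiteness of Tate--Shafarevich
groups, we show that the Brauer--Manin obstruction is the only obstruction to
weak approximation for zero-cycles on $X$, modulo every integer.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $k$. Conjectures of
Colliot-Th\'el\`ene and Sansuc and of Kato and Saito predict that a family of
local zero-cycles orthogonal to $\Br(X)$ can be approximated by a global
zero-cycle, see \cite{CT,KS}. For a curve this follows from the finiteness of
the Tate--Shafarevich group of the Jacobian \cite{Sa}. It is also known for many
fibrations into rationally connected varieties \cite{HW}, and for certain
products in which at most one factor is a curve \cite{Li}.

The first case left out by these results is a product of two elliptic curves.
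Here the transcendental Brauer group pairs with the local Albanese kernels, and
one has to construct global cycles in the Albanese kernel. Evidence for the
conjecture has been obtained for self-products of curves with complex
multiplication \cite{GK} and for some Kummer surfaces \cite{GL}. Quadratic twists
are used in \cite{CSS} to study zero-cycles on surfaces dominated by products of
hyperelliptic curves. To our knowledge the conjecture has remained open for
products of two non-isogenous elliptic curves, even if all Tate--Shafarevich
groups are finite.

We write $w$ for local and global root numbers, and consider two conditions on
an elliptic curve $E$ over $k$.
\begin{itemize}
\item[(F)] The group $\Sha(E/L)$ is finite for every finite extension $L/k$.
\item[(H)] $\End_k(E)=\Z$, and there are a place $v$, a finite extension $k'/k_v$
and a quadratic field extension $k''/k'$ such that $w(E/k'')=-1$.
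\end{itemize}
Condition (F) is conjectured to hold always. Condition (H) holds for every $E$ if
$k$ has a real place (take $k''=\mathbb C$). It holds over every $k$ if $j(E)$ is
not integral (take $k'$ over which $E$ has split multiplicative reduction).

\begin{theo}\label{main}
Let $X=E_1\times\dots\times E_r$, where the $E_i$ are pairwise non-isogenous
elliptic curves over $k$ satisfying {\rm (F)} and {\rm (H)}. Let
$z_v\in\CH_0(X_{k_v})$ be a family of classes of degree $d$, indexed by the places
of $k$ and orthogonal to $\Br(X)$. Then for any $n\geq1$ and any finite set of
places $S$ there is a class $z\in\CH_0(X)$ of degree $d$ such that
$z-z_v\in n\CH_0(X_{k_v})$ for all $v\in S$.
\end{theo}

Isogenies are understood over $k$. The theorem covers the prime $2$, the primes of
bad or supersingular reduction, and the primes $p$ for which $E_i[p]$ is reducible.

\begin{cor}
Let $E_1,E_2$ be as in Theorem \ref{main}. The conclusion of that theorem holds
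for the Kummer surface $Y$ of $E_1\times E_2$ and every odd $n$.
\end{cor}
\pf As $Y(k)\ne\emptyset$, we can take $d=0$. Let $\pi:X'\to Y$ be the double
cover by a blow-up of $E_1\times E_2$. By corestriction, $(\pi^*z_v)$ is orthogonal
to $\Br(X')$. The groups $\CH_0$ and $\Br$ are birational invariants, so this
family is approximated by a global class $z'$. Take $z=\frac{n+1}2\pi_*z'$.\qed

Theorem \ref{main} is deduced from a classification of reciprocity laws. Fix a
prime $p$ and a finite set $S$ containing the archimedean places, the places above
$p$, and the places of bad reduction of $E_1$ and $E_2$. A {\em reciprocity law}
of exponent $p^a$ is a family of bi-additive maps
$$\chi_{k'}:E_1(k')\times E_2(k')\to p^{-a}\Z/\Z,$$
one for each finite extension $k'$ of each $k_v$, $v\in S$. We require the family
to be compatible with $k_v$-isomorphisms, and to satisfy
$\sum_{w|S}\chi_{L_w}(P,Q)=0$ for all finite extensions $L/k$ and all
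$P\in E_1(L)$, $Q\in E_2(L)$. We write $\delta$ for Kummer maps and $G_k$ for the
absolute Galois group.

\begin{theo}\label{main2}
Let $E_1,E_2$ be non-isogenous elliptic curves over $k$ satisfying {\rm (F)} and
{\rm (H)}. For every reciprocity law $\chi$ there are an integer $N$ and a
$G_k$-equivariant pairing $e:E_1[p^N]\times E_2[p^N]\to\mu_{p^N}$ such that
$$\chi_{k'}(P,Q)=\inv_{k'}\,e(\delta P\cup\delta Q)\quad\text{for all } k',P,Q.$$
\end{theo}

The right hand side is the value at $(P,Q)$ of the element of
$\Br(E_1\times E_2)$ attached to $e$ by Skorobogatov and Zarhin \cite{SZ}; we use
it in the form given in \cite[\S5.1]{IS}.

These results do not settle the conjecture for all products of elliptic curves.
They depend on (F), as does the case $r=1$. They do not cover isogenous factors or
curves failing (H). We also prove the conjecture in the approximation form above,
and make no claim about its formulation with completed Chow groups.

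Theorem \ref{main} is reduced to Theorem \ref{main2} in Section \ref{s2}. In
Section \ref{s3} we show that local points satisfying all cup-product relations
come from Selmer classes over a suitable extension. In Section \ref{s4}, the main
step, we turn these classes into rational points over an extension with group
$(\Z/p)^2$. The proof is completed in Section \ref{s5}.

Producing points from parity and the finiteness of $\Sha$ is Swinnerton-Dyer's
method \cite{SD}. Dihedral twists, and twisting at primes with no local
cohomology, come from Mazur and Rubin \cite{MR,MR2}. We need to control the Selmer
group of a twist modulo a high power of $p$. For this we combine Shafarevich's
shrinking argument \cite[IX.6]{NSW}, Smith's use of cubes of twists \cite{Sm},
and an estimate of Babai, Nisan and Szegedy \cite{BNS}. The device of changing a
pairing on Selmer classes by putting a commutator into a Frobenius element occurs
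in \cite{Mo} and \cite[\S3]{OA}.

\section{Proof of Theorem \ref{main}}\label{s2}

\begin{lem}\label{frat}
Let $\Gamma$ be a quotient of $G_k$ which is a $p$-adic Lie group and is ramified
at finitely many places. There is a finite set of places $S_0$ such that
$G_L\to\Gamma$ is surjective whenever $L$ has a place with completion $k_v$ above
each $v\in S_0$.
\end{lem}
\pf The Frattini quotient of $\Gamma$ is finite \cite[10.6]{Se}. Choose $S_0$ so
that the Frobenius elements represent all its conjugacy classes. A subgroup of a
finite group which meets every conjugacy class is the whole group.\qed

We now assume Theorem \ref{main2}. Let $\pi_i:X\to X$ replace the $i$-th
coordinate by $0$. For any field $K\supset k$ these commuting idempotents give a
decomposition
$$\CH_0(X_K)=\bigoplus_{J\subset\{1,\dots,r\}}C_J(K).$$
The group $C_J(K)$ is generated by the norms, from finite extensions, of the symbols
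$$\{P_i\}_{i\in J}=\prod_{i\in J}([P_i]-[0])\times\prod_{i\notin J}[0].$$
These are additive in each $P_i$. Each component of $(z_v)$ is orthogonal to
$\Br(X)$, so we may assume that $z_v\in C_J(k_v)$ for a fixed $J$, and that
$n=p^a$. The case $J=\emptyset$ is trivial. The case $|J|=1$ is the Cassels--Tate
dual exact sequence \cite[I.6.13, I.6.14]{Mi}: if $\Sha(E_i/k)$ is finite, then
$E_i(k)$ is dense in the annihilator of $\H^1(k,E_i)$ in $\prod_vE_i(k_v)$, where
the archimedean factors are taken modulo their identity components.

Suppose that $1,2\in J$. Let $\Gamma$ be the image of $G_k$ acting on
$T_pE_1\times T_pE_2$. Enlarge $S$ so that it contains the archimedean, $p$-adic and
bad places, the places occurring in (H), and the set $S_0$ of Lemma \ref{frat}.
It is enough to show that any homomorphism
$$(\chi_v):\bigoplus_{v\in S}C_J(k_v)\to p^{-a}\Z/\Z$$
vanishing on $C_J(k)$ also vanishes on $(z_v)$.

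If $J=\{1,2\}$, then $(P,Q)\mapsto\chi_v(N_{k'/k_v}\{P,Q\})$ is a reciprocity law.
Let $e$ be given by Theorem \ref{main2}. Let $\alpha\in\Br(X)$ be the cup-product,
with respect to $e$, of the pullbacks of the torsors $[p^N]:E_i\to E_i$, $i=1,2$.
Then $\chi_v$ is the evaluation of $\alpha$ for $v\in S$. For $v\notin S$ the
evaluation of $\alpha$ is zero, since Kummer classes are unramified. Hence
$\sum_{v\in S}\chi_v(z_v)=0$.

If $1,2,3\in J$, we claim that $\chi_v=0$. Take a symbol $\{P_i\}$ over a finite
extension $k'/k_v$. By Krasner's lemma there is a number field $L\supset k$ with
two places $w,w'$ having completion $k'$, and with a further place of degree $1$
above each place of $S$. Approximating $x$-coordinates and adjoining square roots
which exist at all these places, we may assume that there are points
$P_i'\in E_i(L)$, $i\in J\setminus\{1,2\}$, with the following properties:
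$P_i'\equiv P_i$ modulo $p^a$ at $w$, and $P_3'\equiv0$ modulo $p^a$ at $w'$.

Fixing these entries of the symbols, we obtain a reciprocity law for $E_1,E_2$
over $L$. The hypotheses of Theorem \ref{main2} hold over $L$, since $G_L$ maps
onto $\Gamma$ and $L$ has places of degree $1$ above the places in (H). So this
law is given by a pairing $e$, which is in fact $G_k$-equivariant. Therefore its
components at $w$ and $w'$ coincide. The component at $w'$ is zero, and the claim
follows.\qed

\section{Selmer classes with given localisations}\label{s3}

Let $M_1,M_2$ be finite $G_k$-modules killed by $p^N$, with Cartier duals $M_i^D$.
Let $k'/k$ be a finite Galois extension containing $\mu_{p^N}$ and splitting both
modules. Assume that $\H^1(k'/k,M_i^D)=0$ for $i=1,2$. Let $S$ be a finite set
containing the archimedean and $p$-adic places and the places ramified in $k'$.
Suppose that we are given $\xi_{i,v}\in\H^1(k_v,M_i)$, $v\in S$, such that
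\begin{equation}\label{orth}
\sum_{v\in S}\inv_v\,e(\xi_{1,v}\cup\xi_{2,v})=0
\quad\text{for all }e\in\Hom_{G_k}(M_1\otimes M_2,\mu_{p^N}).
\end{equation}

\begin{lem}\label{pt}
There are classes $\eta_i\in\H^1(k,M_i)$ with components $\xi_{i,v}$ at $S$ such
that, at each $v\notin S$, either both are unramified or one of them is zero.
\end{lem}
\pf By Chebotarev's theorem, a class in $\H^1(k,M_1^D)$ which vanishes at almost
all places is zero. By Poitou--Tate duality we can therefore prescribe $\eta_1$ at
any finite set of places. Using additional places split in $k'$, we arrange that
$\eta_1$ maps $G_{k'}$ onto $M_1$. Let $\Xi_1$, respectively $\Xi_0$, be the set of
places outside $S$ where $\eta_1$ is ramified, respectively zero.

We look for $\eta_2$ with the given components at $S$, zero at $\Xi_1$, and
unramified outside $S\cup\Xi_0$. By Poitou--Tate duality it exists if
$(\xi_{2,v})_{v\in S}$ is orthogonal to every $\omega\in\H^1(k,M_2^D)$ which is
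unramified outside $S\cup\Xi_1$ and zero at $\Xi_0$. By Chebotarev's theorem such
an $\omega$ vanishes on the kernel of $\eta_1:G_{k'}\to M_1$. So
$\omega=f_*\eta_1$ for an equivariant map $f:M_1\to M_2^D$, and (\ref{orth})
applies.\qed

\begin{prop}\label{move}
There are an extension $L/k$ of odd degree, in which $S$ splits completely, and
classes $\xi_i\in\H^1(L,M_i)$, unramified outside $S$, with the following
property. For each $v\in S$ the pair $(\xi_1,\xi_2)$ equals
$(\xi_{1,v},\xi_{2,v})$ at one place above $v$, and equals $(\xi_{1,v},0)$,
$(0,\xi_{2,v})$ or $(0,0)$ at each of the others.
\end{prop}
\pf Put $H=M_1\times M_2$ and $m=p^N$. As in the Godeaux--Serre construction, take
a linear representation $V$ of $H$ such that $H$ acts freely on an open subset
$U\subset\P(V)$ with complement of codimension at least $2$. The {\em class} of a
point of $U/H$ is the class of its fibre in $U$. This torsor is constant on a
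small analytic neighbourhood of any local point. The twists of $\P(V)$ by
$H$-torsors are projective spaces, so the $k$-points of a given class satisfy weak
approximation among the local points of that class.

Choose distinct $k$-points $y_0,y_1,y_2$ with classes $(0,0)$, $(\eta_1,0)$,
$(0,\eta_2)$. By Bertini's theorem they lie on a smooth, projective, geometrically
connected curve $Y_0\subset U/H$ cut out by hypersurfaces of large degree in
$\P(V)/H$. Let $g\geq1$ be its genus. We shall use that
$\mathrm{Sym}^{2g}\to\mathrm{Pic}^{2g}$ is smooth, also in families of curves.

Let $\Xi_i$ be the set of places outside $S$ where $\eta_i$ is ramified, and let
$v\in\Xi_1$, so that $\eta_{2,v}=0$. Choose $y_{3,v}\in Y_0(k_v)$ close to but
different from $y_1$. Choose a totally ramified closed point $x_v$ of degree $m$
close to the divisor $my_1$. The class of $x_v$ is unramified, because inertia at
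$v$ acts trivially on $H$ and $v\nmid p$. By smoothness,
\begin{equation}\label{lin}
y_{3,v}+(m-1)y_1+2g\,y_0\sim x_v+D_v,
\end{equation}
where $D_v$ is effective and so close to $2g\,y_0$ that its points have trivial
class. We make the symmetric choices at $\Xi_2$.

Take a $k$-point $y_3$ of class $(\eta_1,\eta_2)$ close to all the $y_{3,v}$.
Four distinct points impose independent conditions on our hypersurfaces. So there
is a curve $Y$ of the same kind as $Y_0$, passing through $y_0,\dots,y_3$, which
is close to $Y_0$ at $\Xi_1\cup\Xi_2$. By the implicit function theorem,
(\ref{lin}) persists on $Y$ with $y_3$ in place of $y_{3,v}$. On $Y$ consider the
divisor of odd degree
$$D=y_3+(m-1)(y_1+y_2)+2gs\,y_0.$$
By (\ref{lin}), for $v\in\Xi_1\cup\Xi_2$ the system $|D|$ has a member over $k_v$
all of whose points have unramified class.

For $v\in S$ let $B_v$ be a sum of $2g$ distinct $k_v$-points close to $y_0$. The
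group $\prod_{v\in S}\mathrm{Jac}(Y)(k_v)$ is compact, so there are arbitrarily
large $s$ for which all the classes $s(B_v-2g\,y_0)$ are close to $0$. Fix such an
$s$. In $y_3+(m-1)(y_1+y_2)+sB_v$ move the points slightly so that they become
distinct, and use one copy of $B_v$ to correct the divisor class. This gives a
member of $|D|$ consisting of distinct $k_v$-points, one close to $y_3$ and the
others close to $y_0$, $y_1$ or $y_2$.

By Hilbert's irreducibility theorem with weak approximation \cite{Ek}, the system
$|D|$ contains a closed point $y$ close to the chosen members at
$S\cup\Xi_1\cup\Xi_2$. We also take it close to $D$ at the finitely many other
places where the torsor does not extend to a proper model of $Y$. Let $L=k(y)$
and let $(\xi_1,\xi_2)$ be the class of $y$.\qed

\section{From Selmer classes to rational points}\label{s4}

\subsection{Statement}

Put $q=2$ if $p$ is odd and $q=3$ if $p=2$. Let $E_1,E_2$ be elliptic curves
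satisfying (F) over a number field $K_0$. If $p=2$, let $K=K_0$. If $p$ is odd,
let $K/K_0$ be a quadratic extension and fix $\tau\in G_{K_0}\setminus G_K$. All
conditions involving $\tau$ are to be omitted when $p=2$.

Let $F/K_0$ be an extension of degree $q$ whose Galois closure $\widetilde F$ has
group $S_q$. Let $A_i$ be the kernel of the trace $R_{F/K_0}E_i\to E_i$. It is a
twist of $E_i\otimes\Lambda$, where $\Lambda\subset\Z^q$ is the lattice of vectors
with sum zero. Let $\Gamma$ be the image of $G_K$ acting on $T_pE_1\times T_pE_2$.
We assume the following.
\begin{itemize}
\item[(A1)] The map $G_K\to\Gamma\times S_q$ is surjective, and the image of
$\Z_p[G_K]$ in $\End(T_pA_1)\times\End(T_pA_2)$ contains $p^c$ times this ring.
\item[(A2)] The groups $A_i(K_0)$ and $A_i(K)$ have odd rank for $i=1,2$.
\end{itemize}
Fix $a\geq1$ and put
$$m=a+2c+7,\qquad N=2m,\qquad G=(\Z/p)^2 .$$

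\begin{prop}\label{points}
Let $\xi_i\in\Sel_{p^N}(A_i/K_0)$ be non-zero modulo $p$, and let $S_1$ be a finite
set of places of $K$. There is a $G$-Galois \'etale algebra $K_\psi$ over $K$,
split at $S_1$, with the following property. For $i=1,2$ and any $g\in G$, some
point of $A_i(K_\psi)$ has image $\xi_{i,v}\otimes(g-1)$ in
$(A_i(K_v)/p^a)\otimes\Z[G]$ for all $v\in S_1$. The local splittings of $K_\psi$
used here do not depend on $i$ or $g$.
\end{prop}

It is essential that $N$ depends only on $a$ and $c$, and not on the size of the
Selmer groups.

\subsection{Preliminaries}

Put $A=A_1\times A_2$, $M_i=A_i[p^N]$, $M=M_1\oplus M_2$ and $\mu=\mu_{p^N}$. The
scalar product on $\Lambda$ has discriminant $q$. Together with the Weil pairings
it gives a perfect alternating pairing $e:M\times M\to\mu$, for which the local
Kummer images are their own annihilators. We fix an isomorphism
$\log:\mu\to\Z/p^N$, and regard local invariants as elements of $\Z/p^N$.

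Let $K'=K\widetilde F(E_1[p^N],E_2[p^N])$. By (A1), $\Gal(K'/K)$ has a normal
subgroup of order $q$ without invariants in $M$. Hence
\begin{equation}\label{van}
\H^j(K'/K,D)=0\quad\text{for all $j\geq0$ and all subquotients $D$ of sums of copies of $M$.}
\end{equation}
Fix $\sigma\in G_K$ which generates a pro-$q$-group and maps to
$(1,\text{$q$-cycle})\in\Gamma\times S_q$.

Enlarge $S_1$ to a $\tau$-stable set containing the archimedean and $p$-adic places
and the bad places of the $E_i$ and of $A$. By (\ref{van}) and Chebotarev's theorem
there is a finite $\tau$-stable set $Z$ of places outside $S_1$, split in $K'$,
with the following property. For each simple subquotient $D$ of $M$, a class in
$\H^1(K,D)$ which is unramified outside $S_1$ and zero at $Z$ is zero. Put
$S=S_1\cup Z$. A place $v\notin S$ is {\em silent} if $\Frob_v-1$ is bijective on $M$.

\begin{lem}\label{inj}
Let $D$ be a finite $G_K$-module whose simple subquotients occur in $M$. Then
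$\H^j(K_v,D)=0$ for all $j$ and all silent $v$. Suppose also that $D$ is ramified
only at $S$ and at silent places, and that the decomposition groups at $Z$ act
trivially on $D$. Then a class in $\H^1(K,D)$ which is unramified outside $S$ and
zero at $Z$ is zero.
\end{lem}
\pf For simple $D$, the first statement follows from local duality and the Euler
characteristic formula, and the second from the choice of $Z$. Both pass to
extensions, since $\H^1(K_v,-)$ preserves injections of trivial modules.\qed

Let $\cR=\cR_1\oplus\cR_2\subset\H^1(K,M)$ be the Selmer group with no local
condition at $Z$. By Lemma \ref{inj} it embeds into the free $\Z/p^N$-module
$\bigoplus_{v\in Z}\H^1(K_v,M)$. By Poitou--Tate duality its image is its own
annihilator. The same holds for the analogous group at level $p^j$, which is
$\cR[p^j]$. Counting orders, we see that $\cR$ is free and that this group is
also the reduction $\cR/p^j$. Let $\cK\subset\bigoplus_{v\in Z}\H^1(K_v,M)$ be the
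unramified submodule, which is also free and its own annihilator. Then
\begin{equation}\label{sel}
\Sel_{p^j}(A/K)=(\cR/p^j)\cap(\cK/p^j),\qquad j\leq N.
\end{equation}

Evaluation of cocycles defines a homomorphism
$G_{K'}\to\bigoplus_i\Hom(\cR_i,M_i)$. Let $\cN$ be its image. By (\ref{van}) this
homomorphism is the restriction of a unique class $x\in\H^1(K,\cN)$, which is
unramified outside $S$ and $\tau$-invariant. Each $h\in\cR$ defines a map
$h:\cN\to M$, $\nu\mapsto\nu(h)$, and $hx=h$.

Let $\cB$ be the group of bilinear forms on $\cR$ generated by the forms
$$B_{\nu,\nu'}(h,h')=\log e(\nu(h),\nu'(h')),\qquad\nu,\nu'\in\cN .$$
By (\ref{van}) no non-zero $h$ is killed by all of $\cN$. Thus $\cN$ generates
$\bigoplus_i\Hom(\cR_i,M_i)$ over $\End(M_1)\times\End(M_2)$, and by (A1) it
contains $p^c$ times this module. Therefore
\begin{equation}\label{big}
\cB\text{ contains $p^{2c}$ times any bilinear form for which $\cR_1$ and $\cR_2$ are orthogonal.}
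\end{equation}
Put $\cP=\bigoplus_{v\in S}\H^1(K_v,\cN)$, and let $\langle\ ,\ \rangle$ be the sum
over $S$ of the local pairings defined by $e$. For $y,y'\in\cP$ the form
$(h,h')\mapsto\langle hy,h'y'\rangle$ lies in $\cB$. Indeed, an element of
$\cR\otimes\cR$ annihilating $\cB$ defines the zero pairing $\cN\times\cN\to\mu$,
so it annihilates this form too.

\subsection{Twisting}

Let $H$ be a finite abelian $p$-group. We call $\psi:G_K\to H$ {\em admissible} if
it is trivial on the decomposition groups at $S$ and is ramified only at silent
places. For odd $p$ we also require that these places are split over $K_0$, and
that $\psi(\tau g\tau^{-1})=\psi(g)^{-1}$.

For a $G_K$-module $D$ put $D_\psi=D\otimes\Z[H]$, with $G_K$ acting on $\Z[H]$
through $\psi$. Fixing a place $\bar v$ of $\overline K$ above each $v\in S$, we
identify $\H^1(K_v,D_\psi)$ with $\H^1(K_v,D)\otimes\Z[H]$. Let a bar denote the
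involution of $\Z[H]$ inverting $H$. We extend all pairings linearly in the first
variable and antilinearly in the second. The pairing $\langle\ ,\ \rangle$ is then
Hermitian.

A {\em lift} is a class $x_\psi\in\H^1(K,\cN_\psi)$, unramified outside $S$, which
maps to $x$ under the augmentation. Its {\em deviation} is
$$\partial=(x_{\psi,v}-x_v\otimes1)_{v\in S}\ \in\ \cP\otimes\Z[H].$$
Its {\em form} is $\Phi\in\cB\otimes\Z[H]$, given by
$\Phi(h,h')=\langle h\partial,h'\rangle$. For any $\Phi\in\cB\otimes\Z[H]$ put
$$\Phi^*(h,h')=\overline{\Phi(h',h)},\qquad
\Phi^\tau(h,h')=\overline{\Phi(\tau h,\tau h')} .$$
Global reciprocity, applied to $hx_\psi\cup h'x_\psi$, gives
\begin{equation}\label{rec}
(\Phi+\Phi^*)(h,h')=-\langle h\partial,h'\partial\rangle .
\end{equation}

\begin{lem}\label{lift}
Let $\psi:G_K\to H$ be admissible and let $H\to H'$ be surjective. Then any lift
over $H'$ comes from a lift over $H$.
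\end{lem}
\pf Let $D$ be the kernel of $\cN\otimes\Z[H]\to\cN\otimes\Z[H']$. We work with the
Galois group of the maximal extension unramified outside $S$ and the places
ramified for $\psi$. The obstruction is a class in $\H^2$ of $D$. It is zero at
$S$, where the sequence splits, and at silent places. The group of such classes is
dual to the group of locally trivial classes in $\H^1$ of $D^D$, which is zero by
Lemma \ref{inj}.\qed

\begin{lem}\label{char}
Let $\Omega\supset K'$ be a finite Galois extension of $K_0$, let $S'\supset S$ be
a finite set of places, and let $\gamma$ be a commutator of elements of $G_{K'}$.
There are infinitely many places $\ell$ of $K$, of degree $1$ over $K_0$, with
Frobenius element $\sigma\gamma$ in $\Gal(\Omega/K)$, for which there is a
character $\theta':G_K\to\Z/p^N$ with the following properties. It is trivial at
$S'$, it is unramified outside $\ell$, and
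$$\inv_\ell(\theta'\cup\kappa)=-\log\kappa(\Frob_\ell)$$
for every unramified class $\kappa\in\H^1(K_\ell,\mu)$.
\end{lem}
\pf Enlarge $S'$ so that it is $\tau$-stable and the ring of $S'$-integers is
principal. Both $\sigma$ and $\gamma$ fix $\mu$ and the $p^N$-th roots of the
$S'$-units. By Chebotarev's theorem we can choose $\ell$ so that, in addition, all
$S'$-units are $p^N$-th powers at $\ell$. Class field theory gives a character
trivial at $S'$, unramified outside $\ell$, and surjective on the inertia group at
$\ell$. It remains to multiply it by a unit.\qed

We put $\theta=\theta'$ if $p=2$, and $\theta(g)=\theta'(g)-\theta'(\tau^{-1}g\tau)$
if $p$ is odd. This character is admissible; we say that it is {\em attached to}
$\gamma$.

For a matrix $u\in\{0,1\}^{d\times r}$ put
$\varrho(u)=\sum_{j=1}^r\prod_{i=1}^du_{ij}$.

\begin{lem}\label{cube}
Fix integers $d,D$ and a finite abelian $p$-group $B$, and let $r$ be large in
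terms of these. Let $f_1,\dots,f_d:\{0,1\}^{d\times r}\to B$ be polynomials of
degree at most $D$ such that $f_i(0)=0$ and $f_i$ does not involve the $i$-th row.
Then the $f_i$ have a common zero $u$ with $\varrho(u)\equiv1\bmod p$.
\end{lem}
\pf Modulo $p$, the function $\binom{y-1}{p^j-1}$ is the indicator of
$y\in p^j\Z$. So the indicator of the common zero set $U$ is a non-zero multilinear
polynomial over $\F_p$ of degree at most some $D'$ independent of $r$. Such a
polynomial is non-zero on a proportion at least $2^{-D'}$ of the cube.

Let $\zeta\ne1$ be a complex $p$-th root of unity. The function $1_U$ is a product
of $d$ functions bounded by $1$, each independent of one row. Applying the
Cauchy--Schwarz inequality once for each row, as in \cite{BNS}, we get
$$\big|\mathbb E\,1_U\,\zeta^{\varrho}\big|^{2^d}\leq
\big|\mathbb E\,\zeta^{(y_1-y_1')\cdots(y_d-y_d')}\big|^r,$$
where the $y_i,y_i'\in\{0,1\}$ are independent and uniform. The right hand side
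tends to $0$ as $r\to\infty$. So $\varrho$ takes every value modulo $p$ on $U$.\qed

\subsection{Prescribing the form}

Let $I\subset\Z[G]$ be the augmentation ideal, let $R=\Z[\zeta_p]$ and let
$\lambda=\zeta_p-1$. The maximal order $\cO$ of $I\otimes\Q$ is a product of copies
of $R$. We have $p^2\cO\subset I$, $I\cO=\lambda\cO$ and $pI\subset I^2$. For
$d_0=(p-1)(m+2)$ it follows that
\begin{equation}\label{ideal}
p^{m+4}\cO\subset I^{d_0}\subset p^mI,\qquad I^{2d_0-1}\subset p^NI .
\end{equation}

For odd $p$ choose $g_v\in G_K$, $v\in S$, with
$\tau\bar v=g_v\overline{\tau v}$. A {\em good pair} consists of an admissible
$\psi:G_K\to G$ which kills all the $g_v$, and a lift $x_\psi$ with deviation in
$\cP\cdot I^{d_0}$.

The form of a good pair satisfies $\Phi^*=-\Phi$, by (\ref{rec}) and
(\ref{ideal}). Applying reciprocity to two such lifts, we see that $\Phi$ depends
only on $\psi$. For odd $p$ let $\tau$ act on $\cN_\psi$ by
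$\nu\otimes b\mapsto\tau\nu\otimes\bar b$. As $\psi(g_v)=1$, the class
$\tau x_\psi$ is a lift with deviation $\overline{\tau\partial}$. Hence
$\Phi^\tau=\Phi$.

Put $\fs(y)=y-y^*$ if $p=2$, and $\fs(y)=(y-y^*)+(y-y^*)^\tau$ if $p$ is odd. Let
$\cA_d=\fs(\cB\cdot I^d)$.

\begin{prop}\label{form}
Every element of $\cA_{d_0}$ is the form of a good pair.
\end{prop}
\pf The trivial pair has form $0$, and $\cA_{2d_0-1}=0$. So it is enough to prove
the following. Let $(\psi,x_\psi)$ be a good pair with deviation $\partial$ and
form $\Phi$. Let $d\geq d_0$, let $\nu,\nu'\in\cN$ and let $g_1,\dots,g_d\in G$.
Then there is a good pair whose form is
\begin{equation}\label{goal}
\Phi+\fs\big(B_{\nu,\nu'}(g_1-1)\cdots(g_d-1)\big)\quad\text{modulo }\cA_{d+1}.
\end{equation}
Let $C$ be a cyclic group of order $p^N$, and let $t_1,\dots,t_d$ be the standard
generators of $C^d$. In $\Z[G\times C^d]$ let $I_i=(t_i-1)$ and $J=I_1\cdots I_d$.
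The integer $r$ below is large enough for the use of Lemma \ref{cube} in Step 2.

\medskip
{\em Step 1: choice of characters.} For $i<d$ and $j\leq r$ choose characters
$\theta_{ij}$ attached to $\gamma=1$ and ramified at disjoint sets of places. They
define an admissible map to $H'=C^{(d-1)r}$, whose generators we denote by
$t_{ij}$. By Lemma \ref{lift} extend $x_\psi$ to a lift over $G\times H'$. Let
$x'$ be a cocycle representing its image over $H'$.

Let $K''/K'$ be the extension cut out by the $\theta_{ij}$. The inertia groups at
the new places generate $H'$ and are killed by $x$. So $x'(G_{K''})$ is a
$\Z[H']$-submodule of $\cN\otimes\Z[H']$ which maps onto $\cN$. By Nakayama's lemma
it is the whole module. Choose $\beta,\beta'\in G_{K''}$ with
$x'(\beta)=\nu\otimes1$ and $x'(\beta')=\nu'\otimes1$. Choose $s_{ij}\in G_{K'}$
mapping to $t_{ij}$. Writing $[g,g']=gg'g^{-1}g'^{-1}$, put
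$$\beta_j=[s_{1j},[s_{2j},\dots[s_{d-1,j},\beta]\dots]],\qquad
\gamma_j=[\beta_j,\beta'].$$
Then $x'(\beta_j)=\nu\otimes\prod_{i<d}(t_{ij}-1)$ and $x'(\gamma_j)=0$.

For $u'\in\{0,1\}^{(d-1)\times r}$ let $x'(u')$ be the image of $x'$ under
$t_{ij}\mapsto t_i^{u'_{ij}}$. Suppose that $x'(u')$ has deviation zero. For
$h,h'\in\cR$ put $X=hx'(u')$ and $Y=h'x'(u')$. For $t\in C^{d-1}$, $t\neq1$, let
$(\ ,\ )$ be the coefficient of $t$ in the extended pairing $e$. The corresponding
cup-product $X\cup Y\in\H^2(K,\mu)$ is zero at every place. So there is a
continuous cochain $\phi$ with $d\phi=X\cup Y$. Fix one for each choice of
$u',h,h',t$.

Choose $\Omega\supset K''$ so that $x'$ and all the cochains $\phi$ are inflated
from $\Gal(\Omega/K)$. Let $S'$ contain $S$ and the places ramified in $\Omega$. By
Lemma \ref{char} choose characters $\theta_{dj}$ attached to $\gamma_j$, at places
$\ell_j\notin S'$ lying over distinct places of $K_0$. Extend our lift over
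$G\times H'$ to a lift over $G\times C^{dr}$.

\medskip
{\em Step 2: choice of a point of the cube.} For $u\in\{0,1\}^{d\times r}$ the
substitution $t_{ij}\mapsto t_i^{u_{ij}}=1+u_{ij}(t_i-1)$ gives a lift $x(u)$ over
$G\times C^d$, for $\psi$ and the characters $\theta_i=\sum_ju_{ij}\theta_{ij}$.
The augmentation ideal of $(\Z/p^N)[C^d]$ is nilpotent. So the deviation
$\partial(u)$ is a polynomial in $u$ whose degree and target are bounded
independently of $r$.

The polynomial $\partial(u)|_{t_i=1}-\partial$ vanishes at $u=0$ and does not
involve the $i$-th row. Each linear function $\theta_i(g_v)$ involves only one
row. By Lemma \ref{cube} we can fix a common zero $u$ of all these polynomials with
$\varrho(u)\equiv1\bmod p$. Then $\partial(u)-\partial\in\cP\cdot J$, and the form
of $x(u)$ is $\Phi+\Psi$ with $\Psi\in\cB\cdot J$.

\medskip
{\em Step 3: computation of $\Psi$.} Put
$$y=B_{\nu,\nu'}(t_1-1)\cdots(t_d-1),\qquad \Delta=\Psi-\varrho(u)\fs(y).$$
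We claim that
\begin{equation}\label{first}
\Delta\in\cB\cdot J(I+I_d)\ \text{ if }p=2,\qquad
\Delta\in\cB\cdot J(I+I_1+\dots+I_d)\ \text{ if $p$ is odd.}
\end{equation}
We work modulo $I+I_d^2$ and write $T=t_d-1$, $\theta=\theta_d$. Let $u'$ consist of
the first $d-1$ rows of $u$. Then $x'(u')$ has deviation zero, so we have
$X,Y,\phi$ as in Step 1. The class $hx(u)$ is represented by a cocycle $X+TX_1$,
where $dX_1=-\theta\cup X$. The coefficient of $tT$ in $\Psi(h,h')$ is
$\sum_{v\in S}\inv_v(X_1\cup Y)$.

We apply reciprocity to the $2$-cocycle $X_1\cup Y-\theta\cup\phi$. At $v\in S'$ it
equals $X_1\cup Y$. For $v\in S'\setminus S$ this has invariant $0$, since either
$v$ is silent or both factors are unramified. At the remaining places other than
the $\ell_j$ and $\tau\ell_j$, all our cochains are unramified, and again the
invariant is $0$.

The place $\ell_j$ is silent, so there $X+TX_1=d(\alpha+T\alpha_1)$. This means
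that $X=d\alpha$ and $X_1=d\alpha_1+\theta\cup\alpha$. Our cocycle is therefore
cohomologous to $\theta\cup\kappa$, where $\kappa=\alpha\cup Y-\phi$ is unramified.
The relation $X=d\alpha$ holds on the subgroup of $\Gal(\Omega/K)$ generated by
$\sigma$ and $\gamma_j$. So $\kappa$ is a homomorphism from this subgroup to $\mu$.
It kills $\sigma$, whose order is prime to $p$. Using $d\phi=X\cup Y$ we obtain
$$\kappa(\sigma\gamma_j)=-\phi(\gamma_j)
=(X(\beta_j),Y(\beta'))-(X(\beta'),Y(\beta_j)).$$
Put $b=\prod_{i<d}(t_i-1)$. By the normalisation in Lemma \ref{char}, the place
$\ell_j$ contributes to $\Psi$ the term
$$u_{1j}\cdots u_{dj}\,\big(B_{\nu,\nu'}\,b-B_{\nu',\nu}\,\bar b\big)T
\equiv u_{1j}\cdots u_{dj}\,(y-y^*).$$
Here the coefficients at $t\neq1$ determine the coefficient at $t=1$, because all
terms lie in the augmentation ideal of $C^{d-1}$. This proves (\ref{first}) for
$p=2$.

For odd $p$ the same computation applies at $\tau\ell_j$, with $\sigma$, $\beta_j$,
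$\beta'$ and $\log$ conjugated by $\tau$, and with the opposite sign. We have
$$x'(\tau\beta_j\tau^{-1})=\prod_{i<d}(t_{ij}^{-1}-1)\cdot x'(\tau\beta\tau^{-1}).$$
The augmentations of $x'(\tau\beta\tau^{-1})$ and $x'(\tau\beta'\tau^{-1})$ are
$\tau\nu$ and $\tau\nu'$. As $\overline T\equiv-T$, the contribution of
$\tau\ell_j$ is $u_{1j}\cdots u_{dj}(y-y^*)^\tau$ modulo
$\cB\cdot J(I_1+\dots+I_d)$. This proves (\ref{first}).

\medskip
{\em Step 4: specialisation.} Let $\mathrm{sp}:G\times C^d\to G$ be the identity on
$G$ and send $t_i$ to $g_i$. The image of $x(u)$ gives a good pair with form
$$\Phi+\varrho(u)\fs(\mathrm{sp}\,y)+\mathrm{sp}\,\Delta .$$
Since $p\cA_d\subset\cA_{d+1}$, it remains to show that
$\mathrm{sp}\,\Delta\in\cA_{d+1}$. If $p$ is odd, then $\mathrm{sp}\,\Delta$ is a
skew-Hermitian and $\tau$-invariant element of $\cB\cdot I^{d+1}$. So it equals
$\fs(\mathrm{sp}\,\Delta/4)$.

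Let $p=2$. The augmentation ideal of the first copy of $C$ has the basis $t-1$,
$t\ne1$. Split the elements $t\neq1$ into a set $C_+$, the set of their inverses, and
the element of order $2$. Let $\pi_+,\pi_-,\pi_0$ be the corresponding
projections, acting on this tensor factor only. Subtracting (\ref{rec}) for
$x_\psi$ from (\ref{rec}) for $x(u)$, we see that
$$\Delta':=\Delta+\Delta^*\in\cB\cdot(I^{d_0}J+J^2).$$
Since $\pi_-\Delta=(\pi_+\Delta^*)^*$, we have
$$\Delta=\pi_+\Delta-(\pi_+\Delta)^*+(\pi_+\Delta')^*+\pi_0\Delta .$$
Now $\mathrm{sp}\,\pi_0\Delta=0$, because $\mathrm{sp}$ kills the element of order
$2$ of $C$. Next, $\mathrm{sp}\,\pi_+\Delta'\in\cB\cdot(I^{d_0+d}+I^{2d-1})=0$.
Finally $\mathrm{sp}\,\pi_+\Delta\in\cB\cdot I^{d+1}$ by (\ref{first}), since
$d\neq1$. Hence $\mathrm{sp}\,\Delta\in\cA_{d+1}$, which proves (\ref{goal}).\qed

\subsection{Proof of Proposition \ref{points}}

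Put $s=m+2c+4$, so that $N=(s+1)+(a+2)$. Let $W\subset\cR/p$ be the image of
$\Sel_{p^{s+1}}(A/K)$. Decompose $\cR$ and $W$ into the parts $\cR_i^\pm$ and
$W_i^\pm$, according to the factor $A_i$ and the eigenvalue of $\tau$. For $p=2$
there are only the $+$ parts.

By Cassels \cite{Ca}, a finite Tate--Shafarevich group of an elliptic curve has the
form $B\oplus B$. As $q\neq p$, we have
$$\Sha(E_i/F)[p^\infty]=\Sha(E_i/K_0)[p^\infty]\oplus\Sha(A_i/K_0)[p^\infty].$$
So the last group also has the form $B\oplus B$, and the same is true for the
quadratic twists of $A_i$. As $A(K)[p]=0$, it follows from (A2) that $\dim W_i^+$
is odd and $\dim W_i^-$ is even.

Thus $W$ has a basis consisting of $\xi_1,\xi_2$ and of pairs $f_j,f_j'$, each pair
lying in one $W_i^\pm$. Lift $f_j,f_j'$ to elements of $\cR_i^\pm$ which are
Selmer classes modulo $p^{s+1}$. Complete $\xi_1,\xi_2,f_j,f_j'$ to a basis of $\cR$
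adapted to the decomposition. Let $B_0$ be the alternating form with
$B_0(f_j,f_j')=1=-B_0(f_j',f_j)$ which is zero on all other pairs of basis vectors.
By (\ref{big}) and (\ref{ideal}), $B_0\otimes p^s1_{\cO}$ lies in $\cA_{d_0}$. By
Proposition \ref{form} it is the form of a good pair $(\psi,x_\psi)$. Let $K_\psi$
be the \'etale algebra defined by $\psi$.

For a non-trivial character $\rho:G\to R^*$ let $A_{i,\rho}$ be the twist of
$A_i\otimes R$ over $K$ by $\rho\psi$. Let $x_\rho$ be the image of $x_\psi$ under
$\rho$.

\begin{lem}\label{kum}
The reduction of $\xi_ix_\rho$ modulo $p^{a+2}$ is the Kummer class of a point of
$A_{i,\rho}(K)$.
\end{lem}
\pf We first show that $A_{i,\rho}(K)$ is infinite. If $\rho\psi$ is trivial, this
is (A2). If $p=2$, the local conditions for $A_i$ and $A_{i,\rho}$ at level $2$
agree at every place, because $\psi$ is admissible. So their $2$-Selmer groups are
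equal, and their ranks have the same parity. If $p$ is odd, then $A_i$ is an
elliptic curve, and we use the following theorem of Mazur and Rubin
\cite[\S\S6--7]{MR}. Consider a cyclic $p$-extension of $K$ which is dihedral over
$K_0$ and is ramified only at places split over $K_0$. If the $p^\infty$-Selmer
corank of $A_i$ over $K$ is odd, then the $p^\infty$-Selmer group of the
corresponding twist has positive corank. By (F) this gives the assertion.

Take $P\in A_{i,\rho}(K)$ not divisible by $\lambda$. Let $y$ be its Kummer class
modulo $p^N$, and let $z\in\cK\otimes R$ be the localisation of $y$ at $Z$. By
Lemma \ref{inj}, $z\not\equiv0\bmod\lambda$. For $h\in\cR$, both $h$ and $y$ satisfy
the Kummer conditions at $S_1$. So reciprocity for $hx_\rho\cup y$ gives
$$\langle h,z\rangle+\langle h\rho(\partial),y\rangle=0 .$$
By (\ref{ideal}), $\partial$ is divisible by $p^m$. Hence $z\equiv y_0\bmod p^m$ for
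some $y_0\in\cR_i\otimes R$. By Lemma \ref{inj}, the classes $y$ and $y_0x_\rho$ have
the same reduction modulo $p^m$. As $N=2m$, we can replace $y$ by $y_0$ in the
second term. This gives
$$\langle h,z\rangle=-p^sB_0(h,y_0)\quad\text{for all }h\in\cR .$$
Let $\epsilon$ be the $\xi_i$-coordinate of $y_0$. Put $y_1=y_0-\epsilon\xi_i$ and
$z_1=z-\epsilon\xi_i\in\cK\otimes R$. The last equation also holds for $z_1$ and $y_1$.

We claim that $y_1\equiv0\bmod p^{a+2}$. If not, write $y_1=\lambda^ty_2$, where
$\lambda^{t+1}$ divides $p^{a+2}$, the element $y_2$ is non-zero modulo $\lambda$,
and its $\xi_i$-coordinate is zero. Then $z_1=\lambda^tz_2$ with
$z_2\in\cK\otimes R$ and $z_2\equiv y_2\bmod\lambda$. Moreover,
$$\langle h,z_2\rangle\equiv-p^sB_0(h,y_2)\pmod{p^{s+1}} .$$
For $h=f_j$ and $h=f_j'$ the left hand side is zero by (\ref{sel}). So the
$f_j$- and $f_j'$-coordinates of $y_2$ are divisible by $p$. Then the right hand
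side is zero for every $h$. Hence $z_2$ lies in $\cR\otimes R$ modulo $p^{s+1}$, and
by (\ref{sel}) the reduction of $y_2$ modulo $\lambda$ lies in $W$. All its
coordinates in our basis of $W$ are zero, which is a contradiction.

Thus $y\equiv\epsilon\,\xi_ix_\rho\bmod p^{a+2}$. As $z\not\equiv0\bmod\lambda$, the
scalar $\epsilon$ is a unit.\qed

Let $A_i\otimes I$ and $A_i\otimes\cO$ denote the twists by $\psi$. The second is a
product of varieties $A_{i,\rho}$. For $g\in G$ consider
$$(g-1)\xi_ix_\psi\ \in\ \H^1(K,(A_i\otimes I)[p^{a+2}]).$$
By Lemma \ref{kum}, its image in $\H^1(K,A_i\otimes I)$ dies in
$\H^1(K,A_i\otimes\cO)$. As $p^2\cO\subset I$, this image is killed by $p^2$. Hence
the reduction of $(g-1)\xi_ix_\psi$ modulo $p^a$ is the Kummer class of a point of
$(A_i\otimes I)(K)\subset A_i(K_\psi)$. The deviation of $x_\psi$ is divisible by
$p^a$, so the local components of this point are $\xi_{i,v}\otimes(g-1)$. This
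proves Proposition \ref{points}.\qed

\section{Proof of Theorem \ref{main2}}\label{s5}

Let $\Gamma$ be the image of $G_k$ acting on $T_pE_1\times T_pE_2$. By Faltings'
theorem, $V_pE_1$ and $V_pE_2$ are absolutely irreducible and non-isomorphic. The
same then holds for the representations $V_pE_i\otimes\Lambda$ of
$\Gamma\times S_q$. So there is a constant $c$ as in (A1) which depends only on
$\Gamma$ and its action. Put $N=2(a+2c+7)$.

Consider finitely many triples $(k_j,P_j,Q_j)$, where $k_j$ is a finite extension of
some $k_v$, $v\in S$, and $P_j\in E_1(k_j)$, $Q_j\in E_2(k_j)$. Suppose that
\begin{equation}\label{hyp}
\sum_j\inv_{k_j}\,e(\delta P_j\cup\delta Q_j)=0\quad\text{for all }
e\in\Hom_{G_k}(E_1[p^N]\otimes E_2[p^N],\mu_{p^N}).
\end{equation}
By duality for this finite group of pairings, it is enough to show that
$$\Sigma:=\sum_j\chi_{k_j}(P_j,Q_j)=0 .$$
Let $k_i''/k_i'$ be the extensions given by (H) for $E_i$. We enlarge $S$ by the
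places below them and by the set $S_0$ of Lemma \ref{frat}, putting $\chi=0$ at the
new places.

\medskip
{\em The auxiliary fields.} By Krasner's lemma and weak approximation there is a
number field $\tilde k\supset k$ with the following properties. For each $v\in S$
the algebra $\tilde k\otimes k_v$ is the square of an \'etale algebra having $k_v$
as a factor. Moreover, $\tilde k$ has distinct places $w_j$, $v_i$, $v_i'$ with
completions $k_j$, $k_i'$, $k_i'$ respectively. Then $G_{\tilde k}$ maps onto
$\Gamma$, and $w(E_i/\tilde k)=1$.

One of the three non-empty subsets $\Theta\subset\{1,2\}$ satisfies
$\prod_{i\in\Theta}w(E_l/k_i'')=-1$ for both $l=1$ and $l=2$. Choose $F/\tilde k$ of
degree $q$, with local algebra $k_i''\times(k_i')^{q-2}$ at $v_i$ for $i\in\Theta$,
and split at all other places above $S$. If $p=2$, put $\tilde K=\tilde k$. If $p$
is odd, choose a quadratic extension $\tilde K/\tilde k$, with completion $k_i''$ at
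$v_i'$ for $i\in\Theta$, and split at all other places above $S$.

We impose further conditions at places not above $S$. At one place $F$ is inert. At
a second place the inertia group of $F$ is generated by a transposition, and
$\tilde K$ splits. For odd $p$, at a third place $\tilde K$ ramifies and $F$
splits. Then $G_{\tilde k}$ maps onto
$\Gamma\times S_q\times\Gal(\tilde K/\tilde k)$. Local root numbers are trivial
away from $S$, so
\begin{equation}\label{root}
w(E_i/F)=-1,\quad\text{and for odd $p$ also}\quad
w(E_i/\tilde K)=-1,\ \ w(E_i/F\tilde K)=1 .
\end{equation}

\medskip
{\em The Selmer classes.} Define $A_i$ over $\tilde k$ by means of $F$, and put
$M_i=A_i[p^N]$. Let $\tilde S$ be a finite set of places of $\tilde k$ containing the
places above $S$, the places ramified in $F$, and a set given by Lemma \ref{frat}
for $\Gamma\times S_q\times\Gal(\tilde K/\tilde k)$. We include two further places
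$v_1'',v_2''$ which split in $\tilde k(M_1,M_2)$.

Choose $b_1,b_2\in\Lambda$ whose scalar product $b_1\cdot b_2$ is prime to $p$. At
$w_j$, where $F$ splits, put
$$\xi_{1,w_j}=\delta(P_j\otimes b_1),\qquad \xi_{2,w_j}=\delta(Q_j\otimes b_2).$$
At $v_i''$ let $\xi_{i,v_i''}$ be an unramified class which is non-zero modulo $p$.
Let all other $\xi_{i,v}$, $v\in\tilde S$, be zero.

The $S_q$-coinvariants of $\Lambda\otimes\Lambda\otimes\Z_p$ are identified with
$\Z_p$ by the scalar product. So every equivariant pairing on $M_1\times M_2$ is
the product of the scalar product and a pairing $e$ as in (\ref{hyp}). Thus
(\ref{hyp}) implies (\ref{orth}). The vanishing assumed in Section \ref{s3} holds
for the same reason as (\ref{van}). Proposition \ref{move} now gives a field $K_0$
and classes $\xi_i\in\Sel_{p^N}(A_i/K_0)$ which are non-zero modulo $p$.

\medskip
{\em End of the proof.} Put $K=K_0\tilde K$. As $\tilde S$ splits completely in $K_0$,
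condition (A1) holds with our $c$. As $[K_0:\tilde k]$ is odd, the root number
$w(E_i/\tilde k)$ and those in (\ref{root}) do not change on passing to the
composita with $K_0$. Under (F) we have
$(-1)^{\mathrm{rank}\,E_i(L)}=w(E_i/L)$ for every finite extension $L/k$
\cite[Thm.~1.2]{DD}. Since $\mathrm{rank}\,A_i(L)$ is the difference of the ranks
of $E_i$ over $FL$ and over $L$, for $L=K_0$ and $L=K$, condition (A2) follows.

Apply Proposition \ref{points} to the set of places of $K$ above $S$. Take distinct
non-trivial elements $g,g'\in G$. We obtain points $P\in A_1(K_\psi)$ and
$Q\in A_2(K_\psi)$ with local components $\xi_{1,v}\otimes(g-1)$ and
$\xi_{2,v}\otimes(g'-1)$ modulo $p^a$. We regard them as points of $E_1$ and $E_2$
over $F\otimes_{\tilde k}K_\psi$, and apply the reciprocity law to each factor of
this algebra.

The supports of $g-1$ and $g'-1$ meet only in the identity, where both
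coefficients are $-1$. Among the places of $K_0$ above $S$, the classes $\xi_1$ and
$\xi_2$ can both be non-zero only at one place above each $w_j$. There $F$ and $K$
split. So the sum of all local terms is
$$[K:K_0]\,(b_1\cdot b_2)\,\Sigma=0 .$$
Both integer factors are prime to $p$, hence $\Sigma=0$.\qed

\end{document}
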